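\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\inj}{inj}
\newcommand{\I}{\mathcal{I}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{sublemma}[theorem]{Sublemma}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title{Compactness of Isospectral Sets With an Upper Curvature Bound in Dimensions at Most Six}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Let $M_0$ be a closed Riemannian manifold of dimension $n\leq 6$ and let $\kappa\in\mathbb{R}$. We prove that the closed manifolds with the Laplace spectrum of $M_0$ and with sectional curvature at most $\kappa$ form a compact set in the $C^\infty$ topology. In particular, isospectral families of negatively curved manifolds are precompact in dimensions four, five and six, which extends a theorem of Brooks, Perry and Petersen in dimension three. In every dimension, the same conclusion holds under a bound on the $L^{n/2}$ norm of the scalar curvature. The main observation is that an upper curvature bound makes the heat invariant $a_3$ coercive. The main tools are interpolation, a flatness theorem for Hadamard manifolds, and a spectral lower bound for the injectivity radius.
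\end{abstract}

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold, and let $0=\lambda_0<\lambda_1\leq\lambda_2\leq\cdots$ be the eigenvalues of its Laplacian $\Delta$ on functions. Two manifolds are \emph{isospectral} if these sequences agree. Isospectral manifolds have the same dimension and volume, but they need not be isometric, even in negative curvature \cite{Sunada}, and they can occur in continuous families \cite{GW84}. The compactness problem asks whether the spectrum nevertheless controls all derivatives of the metric. We say that $(M_i,g_i)$ \emph{converges smoothly} to $(M,g)$ if for large $i$ there are diffeomorphisms $\phi_i:M\to M_i$ with $\phi_i^*g_i\to g$ in $C^\infty$. A family is \emph{precompact} if every sequence in it has a smoothly convergent subsequence, and \emph{compact} if the limits also belong to the family.

For surfaces the problem was solved by Osgood, Phillips and Sarnak \cite{OPS}. In dimension three, Chang and Yang \cite{CY} proved compactness within a conformal class, and Anderson \cite{Anderson} proved it under a lower bound on the length of the shortest closed geodesic. The closest work to ours is that of Brooks, Perry and Petersen \cite{BPP}. They showed that an isospectral family of negatively curved manifolds has finitely many homeomorphism types in every dimension, and is precompact in dimension three. In higher dimensions, Gursky \cite{Gursky} treated conformal classes with curvature bounded in $L^p$ for some $p>n/2$, and Zhou \cite{Zhou} proved compactness under two-sided bounds on the sectional curvature. Rigidity theorems in negative curvature, such as \cite{CS} and \cite{DDMO}, concern deformations or nearby metrics and give no a priori bounds.

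Negative curvature bounds the curvature on one side only, so these results leave open whether it can tend to $-\infty$ along an isospectral sequence in dimension four or more. We show that it cannot in dimensions four, five and six. The sign of the upper bound turns out to play no role. Given $M_0$ and $\kappa\in\mathbb{R}$, let $\I(M_0,\kappa)$ be the set of isometry classes of closed connected manifolds which are isospectral to $M_0$ and satisfy $\sec\leq\kappa$.

\begin{theorem}\label{main}
Let $M_0$ be a closed connected Riemannian manifold of dimension $3\leq n\leq 6$, and let $\kappa\in\mathbb{R}$. Then $\I(M_0,\kappa)$ is compact. In particular, it contains finitely many diffeomorphism types, and for each $j\geq0$ the $j$th covariant derivative of the curvature tensor is uniformly bounded on it.
\end{theorem}

Thus in these dimensions an isospectral family is precompact \emph{if and only if} its sectional curvatures are bounded above. No conformal class, lower curvature bound, injectivity radius bound or condition on the length spectrum is assumed. Taking $\kappa=0$ shows that isospectral sets of nonpositively curved manifolds are compact, and that isospectral families of negatively curved manifolds are precompact.

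We deduce Theorem \ref{main} from a statement which holds in every dimension. Write $\tau$ for the scalar curvature.

\begin{theorem}\label{critical}
Let $M_0$ have dimension $n\geq3$, and let $\kappa\in\mathbb{R}$ and $\Lambda>0$. Then the set of $M\in\I(M_0,\kappa)$ with $\int_M|\tau|^{n/2}\leq\Lambda$ is compact.
\end{theorem}

The exponent $n/2$ is the scale invariant one, so this bound does not by itself prevent curvature from concentrating at a point. This endpoint case is needed for Theorem \ref{main} in dimension six.

\begin{rem}
We do not know whether Theorem \ref{main} holds for $n\geq7$. By Theorem \ref{critical}, what is missing is exactly a spectral bound on $\int|\tau|^{n/2}$. The invariant $a_3$ that we use cannot supply one; see Remark \ref{cone}.
\end{rem}

The proof has three steps. The first concerns the heat invariant $a_3$, which is the integral of negative gradient terms and of a cubic polynomial in the curvature tensor. For general tensors this polynomial has no sign. We show that it is strictly negative on nonzero tensors of nonpositive sectional curvature, and this bounds the curvature in $L^3$. Donnelly \cite{Donnelly} used a sign condition in a similar way for isospectral Schr\"odinger potentials.

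The second step uses the higher heat invariants. As in \cite{OPS,BPP,Zhou}, their leading terms control derivatives of the curvature. We estimate the remaining terms by interpolation inequalities whose constants depend only on the dimension and the order. The resulting estimate is therefore available before the geometry is under control, and it is unchanged by rescaling.

The third step is a blow-up argument. If the curvature were unbounded, rescaling would produce a complete, simply connected, nonpositively curved manifold which is not flat and has curvature in $L^{n/2}$. We prove that no such manifold exists. To take the limit we need a lower bound on the injectivity radius, and we read this bound from the wave trace.

Section \ref{prelim} fixes conventions and states the results that we quote. The three steps occupy Sections \ref{L3}, \ref{deriv} and \ref{C0}. The injectivity radius bound, Theorem \ref{inj}, is used in Section \ref{C0} and proved in Section \ref{wave}.

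\section{Preliminaries}\label{prelim}

Throughout, $c$ and $C$ denote positive constants which may change from line to line. The condition $\sec\leq\kappa$ passes to smooth limits, so in proving Theorems \ref{main} and \ref{critical} we may increase $\kappa$. From now on $\kappa>0$.

\subsection{Curvature}

We use orthonormal frames and sum over repeated indices in contractions. The sign of the curvature tensor $R$ is chosen so that the sectional curvature of the plane spanned by $e_i,e_j$ is $K_{ij}=R_{ijij}$ (no sum). The Ricci tensor is $\rho_{ij}=R_{ikjk}$, and $|R|^2=R_{ijkl}R_{ijkl}$. In particular $|\sec|\leq|R|$. The same notation applies to any algebraic curvature tensor. We write $I$ for the tensor of constant curvature $1$.

Suppose that an algebraic curvature tensor $A$ has nonnegative sectional curvature. Since $\tau(A)=2\sum_{i<j}K_{ij}$ in every orthonormal basis, all its sectional curvatures lie in $[0,\tau(A)/2]$. The sectional curvatures determine $A$ by polarization, so
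\begin{equation}\label{polar}
|A|\leq C(n)\,\tau(A).
\end{equation}
Applying this to $A=\kappa I-R$, we get
\begin{equation}\label{Rtau}
|R|\leq C(n)(|\tau|+\kappa)\qquad\text{whenever }\sec\leq\kappa.
\end{equation}

\subsection{Heat Invariants}

The heat invariants $a_k=a_k(M,g)$ are defined by the expansion
\[
\sum_j e^{-t\lambda_j}\sim(4\pi t)^{-n/2}\sum_{k\geq0}a_kt^k,\qquad t\to0^+.
\]
They depend only on the spectrum. We have $a_0=\vol(M)$, and for constant $b>0$,
\begin{equation}\label{scale}
a_k(M,bg)=b^{n/2-k}a_k(M,g).
\end{equation}

\begin{theorem}[Sakai \cite{Sakai}; see also \cite{Gilkey75}]\label{sakai}
For every closed manifold,
\[
720\,a_3=\int_M\Big(-\frac19|\nabla R|^2-\frac{26}{63}|\nabla\rho|^2-\frac{142}{63}|\nabla\tau|^2+Q(R)\Big),
\]
where
\begin{align*}
Q(R)={}&\frac59\tau^3-\frac23\tau|\rho|^2+\frac23\tau|R|^2-\frac47\tr(\rho^3)+\frac{20}{63}\rho_{ij}\rho_{kl}R_{ikjl}\\
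&-\frac{8}{63}\rho_{ij}R_{iabc}R_{jabc}+\frac{8}{21}R_{ijkl}R_{klab}R_{abij}.
\end{align*}
\end{theorem}

The formula is written in our sign convention. As a check, it gives $Q=64/7$ on the unit sphere $S^2$ and $Q=120$ on $S^3$. These agree with the known values $a_3/a_0=4/315$ and $1/6$.

For $m\geq1$, an \emph{error term of order $m$} is a linear combination, with coefficients depending only on $n$ and $m$, of integrals over $M$ of complete contractions of tensors
\begin{equation}\label{error}
\nabla^{j_1}R\otimes\cdots\otimes\nabla^{j_q}R,\qquad q\geq3,\qquad\sum_{i=1}^q(j_i+2)=2m+4.
\end{equation}

\begin{theorem}[Gilkey \cite{Gilkey88}; Branson, Gilkey and \O rsted \cite{BGO}]\label{leading}
For each $m\geq1$ there are constants $b_m,c_m>0$ and an error term $\mathcal{E}$ of order $m$ such that, on every closed $n$-manifold,
\[
(-1)^ma_{m+2}=\int_M\big(b_m|\nabla^m\tau|^2+c_m|\nabla^m\rho|^2\big)+\mathcal{E}.
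\]
\end{theorem}

\subsection{Interpolation and Convergence}

\begin{theorem}[Hamilton {\cite[Theorem 12.1]{Ham82}}]\label{interp}
Let $T$ be a tensor field on a closed $n$-manifold. If $1/p+1/q=1/r$ and $r\geq1$, then
\[
\|\nabla T\|_{L^{2r}}^2\leq(2r-2+n)\,\|\nabla^2T\|_{L^p}\|T\|_{L^q}.
\]
\end{theorem}

We use the following form of the Cheeger--Gromov compactness theorem.

\begin{theorem}[{\cite[Theorem 2.3]{Ham95}}]\label{CG}
Let $(M_i,g_i,x_i)$ be complete pointed $n$-manifolds. Suppose that $\sup_i\sup_{M_i}|\nabla^jR|<\infty$ for every $j\geq0$, and that the injectivity radii at $x_i$ are bounded below by a positive constant. Then a subsequence converges in the pointed $C^\infty$ topology to a complete pointed manifold.
\end{theorem}

If the diameters are also bounded, the limit is closed and the subsequence converges smoothly in the sense of the introduction.

\subsection{Almost Positive Ricci Curvature}

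Let $\underline{\rho}$ denote the lowest eigenvalue of the Ricci tensor. We need the following consequence of Aubry's integral version of Bishop's volume bound.

\begin{theorem}[Aubry {\cite[Theorem 1.1]{Aubry}}]\label{aubry}
Let $d\geq2$, $p>d/2$ and $\varepsilon>0$. There is $\delta>0$ such that every closed connected $d$-manifold $\Sigma$ with
$\int_\Sigma(d-1-\underline{\rho})_+^p\leq\delta$ satisfies $\vol(\Sigma)\leq(1+\varepsilon)\vol(S^d)$.
\end{theorem}

\section{Proof of Main Theorem: The $L^3$ Estimate}\label{L3}

This section is devoted to the following bound.

\begin{theorem}\label{L3thm}
Let $M$ be a closed manifold of dimension $n\leq7$ with $\sec\leq\kappa$. Then
\[
\int_M\big(|R|^3+|\nabla R|^2\big)\leq C(n)\big(|a_3|+\kappa^3a_0\big).
\]
\end{theorem}

It follows from a pointwise inequality.

\begin{lemma}\label{Qpos}
Let $A$ be an algebraic curvature tensor with nonnegative sectional curvature in dimension $n\leq7$. Then $Q(A)\geq\frac{5}{63}\tau(A)^3$.
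\end{lemma}

\begin{proof}[Proof of Theorem \ref{L3thm} assuming Lemma \ref{Qpos}]
Put $A=\kappa I-R$. By Lemma \ref{Qpos} and (\ref{polar}), $Q(A)\geq c|A|^3$. Since $Q$ is a homogeneous cubic polynomial, Young's inequality gives
\[
Q(R)=Q(\kappa I-A)\leq-Q(A)+C\big(\kappa|A|^2+\kappa^3\big)\leq-c|R|^3+C\kappa^3.
\]
The three gradient terms in Theorem \ref{sakai} are nonpositive. Therefore
\[
720\,a_3\leq-\int_M\Big(\frac19|\nabla R|^2+c|R|^3\Big)+C\kappa^3a_0,
\]
and the theorem follows.
\end{proof}

The delicate term in $Q$ is the last one, because nonnegative sectional curvature does not give the curvature operator a sign. Let $\mathcal{A}$ be the symmetric operator on $\Lambda^2\mathbb{R}^n$ with matrix $(A_{ijkl})$ in the orthonormal basis $e_i\wedge e_j$, $i<j$. We bound it from below by a polarization argument of the kind introduced by Berger \cite{Berger}.

\begin{sublemma}\label{operator}
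Under the hypotheses of Lemma \ref{Qpos}, every eigenvalue of $\mathcal{A}$ is at least $-\tau(A)/3$.
\end{sublemma}

\begin{proof}
Fix an orthonormal basis and distinct indices $a,b,c,d$. For signs $\epsilon,\delta$, evaluate the nonnegative quantity $A(x,y,x,y)$ at $x=e_a+\epsilon e_b$, $y=e_c+\delta e_d$. Average the result with the one obtained by reversing both signs. This gives
\[
K_{ac}+K_{ad}+K_{bc}+K_{bd}+2\epsilon\delta\,(A_{acbd}+A_{adbc})\geq0.
\]
Taking $(a,b,c,d)=(1,3,2,4)$ and $(1,4,2,3)$, we obtain
\begin{align*}
|A_{1234}+A_{1432}|&\leq\tfrac12(K_{12}+K_{14}+K_{23}+K_{34}),\\
|A_{1243}+A_{1342}|&\leq\tfrac12(K_{12}+K_{13}+K_{24}+K_{34}).
\end{align*}
By the first Bianchi identity, $(A_{1234}+A_{1432})-(A_{1243}+A_{1342})=3A_{1234}$. Hence
\begin{equation}\label{berger}
|A_{1234}|\leq\tfrac13(K_{12}+K_{34})+\tfrac16(K_{13}+K_{14}+K_{23}+K_{24}),
\end{equation}
and likewise for any four distinct indices.

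Now let $\omega$ be a unit bivector. In a suitable orthonormal basis, $\omega=\sum_{i=1}^\ell s_i\,e_{2i-1}\wedge e_{2i}$ with $\sum s_i^2=1$. Here $\ell\leq3$ because $n\leq7$. The diagonal terms of $\langle\mathcal{A}\omega,\omega\rangle$ are nonnegative, and $2|s_is_j|\leq1$ for $i\neq j$. Thus
\[
\langle\mathcal{A}\omega,\omega\rangle\geq-\sum_{i<j}|A_{2i-1,\,2i,\,2j-1,\,2j}|.
\]
Apply (\ref{berger}) to each summand. Each $K_{2i-1,2i}$ occurs at most twice, with coefficient $1/3$. Every other $K_{ab}$ occurs at most once, with coefficient $1/6$. The sum is therefore at most $\frac23\sum_{a<b}K_{ab}=\tau(A)/3$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Qpos}]
If $\tau(A)=0$ then $A=0$ by (\ref{polar}). So by homogeneity we may assume $\tau(A)=1$. Choose a basis in which the Ricci tensor of $A$ is diagonal, with eigenvalues $\rho_i$. Then $\sum_i\rho_i=1$, and
\[
0\leq\rho_i=\sum_{j\neq i}K_{ij}\leq\sum_{a<b}K_{ab}=\frac12.
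\]
It follows that
\[
|\rho|^2\leq\frac12,\qquad\tr(\rho^3)\leq\frac14,\qquad
\rho_{ij}\rho_{kl}A_{ikjl}=\sum_{i\neq k}\rho_i\rho_kK_{ik}\geq0,\qquad
\rho_{ij}A_{iabc}A_{jabc}\leq\frac12|A|^2.
\]
Moreover $|A|^2=4\tr(\mathcal{A}^2)$, so Sublemma \ref{operator} gives
\[
A_{ijkl}A_{klab}A_{abij}=8\tr(\mathcal{A}^3)\geq-\frac83\tr(\mathcal{A}^2)=-\frac23|A|^2.
\]
Substituting these five bounds in the definition of $Q$, we conclude that
\[
Q(A)\geq\Big(\frac59-\frac13-\frac17\Big)+\Big(\frac23-\frac4{63}-\frac{16}{63}\Big)|A|^2=\frac5{63}+\frac{22}{63}|A|^2.\qedhere
\]
\end{proof}

\section{Proof of Main Theorem: The Derivative Estimates}\label{deriv}

In this section the dimension is arbitrary and no curvature bound is assumed unless stated. Fix $m\geq1$, and for $0\leq j\leq m$ put
\[
p_j=\frac{2m+4}{j+2},\qquad N_j=\|\nabla^jR\|_{L^{p_j}}.
\]
Thus $N_0=\|R\|_{L^{m+2}}$ and $N_m=\|\nabla^mR\|_{L^2}$. For $0<j<m$ we have $1/p_{j-1}+1/p_{j+1}=2/p_j$ and $p_j\geq2$. Theorem \ref{interp} then gives $N_j^2\leq CN_{j-1}N_{j+1}$. By the usual convexity argument \cite[Section 12]{Ham82},
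\begin{equation}\label{convex}
N_j\leq C(n,m)\,N_0^{1-j/m}N_m^{j/m},\qquad0\leq j\leq m.
\end{equation}

\begin{theorem}\label{derivthm}
For every closed $n$-manifold and every $m\geq1$,
\[
\int_M|\nabla^mR|^2\leq C(n,m)\Big(|a_{m+2}|+\int_M|R|^{m+2}\Big).
\]
\end{theorem}

We first estimate the error terms.

\begin{lemma}\label{errlem}
Let $\mathcal{E}$ be an error term of order $m$ and let $\varepsilon>0$. There is a constant $C_\varepsilon$, independent of the manifold, such that $|\mathcal{E}|\leq\varepsilon N_m^2+C_\varepsilon N_0^{m+2}$.
\end{lemma}

\begin{proof}
It suffices to treat one contraction of the form (\ref{error}). Its total number of derivatives is $J=2m+4-2q\leq2m-2$. If one factor carries at least $m$ derivatives, we integrate by parts until it carries $m-1$. The other factors then carry at most $m-1$ derivatives together. So we may assume that $j_i\leq m-1$ for all $i$.

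Since $\sum_i1/p_{j_i}=1$, H\"older's inequality and (\ref{convex}) bound the integral by
\[
C\prod_{i=1}^qN_{j_i}\leq C\,N_m^{J/m}N_0^{q-J/m}.
\]
If $J=0$, then $q=m+2$ and we are done. Otherwise apply Young's inequality with exponents $2m/J$ and $2m/(2m-J)$. We have $2m-J=2(q-2)$ and $qm-J=(q-2)(m+2)$. Hence the resulting power of $N_0$ is $2(qm-J)/(2m-J)=m+2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{derivthm}]
Write $S*T$ for a universal linear combination of contractions of $S\otimes T$. By the second Bianchi identity and the Ricci identity, $\nabla^*\nabla R$ is a universal linear expression in $\nabla^2\rho$, plus $R*R$. Differentiate $m-1$ times and commute derivatives. This shows that $\nabla^*\nabla(\nabla^{m-1}R)$ is a universal linear expression in $\nabla^{m+1}\rho$, plus $\sum_{i+j=m-1}\nabla^iR*\nabla^jR$. Pairing with $\nabla^{m-1}R$ and integrating by parts, we get
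\[
\int_M|\nabla^mR|^2=\int_M\nabla^mR*\nabla^m\rho+\mathcal{E}',
\]
where $\mathcal{E}'$ is an error term of order $m$. The Cauchy--Schwarz inequality and Theorem \ref{leading} now give
\[
N_m^2\leq C\int_M|\nabla^m\rho|^2+2|\mathcal{E}'|\leq C\big(|a_{m+2}|+|\mathcal{E}|+|\mathcal{E}'|\big).
\]
Apply Lemma \ref{errlem} with $\varepsilon$ small, and absorb the multiple of $N_m^2$ into the left side.
\end{proof}

Once the curvature is bounded, these integral estimates become pointwise.

\begin{lemma}\label{pointwise}
Let $m_0\geq1$ and let $B_m$, $m\geq m_0$, be positive numbers. Suppose that a closed $n$-manifold $M$ satisfies $|R|\leq1$, $\inj(M)\geq1$, and
\[
|a_{m+2}|+\int_M|R|^{m+2}\leq B_m\qquad\text{for all }m\geq m_0.
\]
Then for each $j$ there is a bound on $\sup_M|\nabla^jR|$ which depends only on $n$, $j$, $m_0$ and the $B_m$.
\end{lemma}

\begin{proof}
Choose $m\geq\max\{m_0,j+1\}$ so large that $p=p_{j+1}>n$. Theorem \ref{derivthm} and (\ref{convex}) bound $N_j$ and $N_{j+1}$. By the Rauch comparison theorem, normal coordinates on any unit ball of $M$ are bi-Lipschitz with a universal constant. On such a ball consider the Lipschitz function $u=|\nabla^jR|$. It is bounded in $L^p$ because $p_j>p$. Its gradient is bounded in $L^p$ because $|\nabla u|\leq|\nabla^{j+1}R|$. Morrey's inequality bounds $u$ at the center of the ball.
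\end{proof}

\section{Proof of Main Theorem: The $C^0$ Estimate}\label{C0}

We need two geometric facts. The first says that isospectral manifolds with an upper curvature bound cannot collapse.

\begin{theorem}\label{inj}
Let $t_0$ be the length of the shortest closed geodesic of $M_0$. Every $M\in\I(M_0,\kappa)$ satisfies
\[
\inj(M)\geq\tfrac12\min\{t_0,\pi/\sqrt\kappa\}.
\]
\end{theorem}

Its proof is given in Section \ref{wave}. The second fact is an integral version of the gap theorems for Hadamard manifolds that go back to Greene and Wu \cite{GreeneWu}. The idea of comparing two volume estimates for large distance spheres appears, under pointwise decay, in \cite{Seshadri}.

\begin{lemma}\label{flat}
Let $X$ be a complete simply connected manifold of dimension $n\geq3$ with $\sec\leq0$. If $\int_X|R|^{n/2}<\infty$, then $X$ is flat.
\end{lemma}

\begin{proof}
Fix $x\in X$ and let $S_t$ be the sphere of radius $t$ about $x$. By the Hessian comparison theorem, its principal curvatures are at least $1/t$. By the Gauss equation, its intrinsic sectional curvatures are at least $t^{-2}-|R|$, where $R$ is the curvature of $X$.

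Let $\Sigma_t$ be $S_t$ with its metric multiplied by $t^{-2}$, and put $d=n-1$. On $\Sigma_t$ we have $\underline{\rho}\geq(d-1)(1-t^2|R|)$. Therefore
\begin{equation}\label{sphere}
\int_{\Sigma_t}(d-1-\underline{\rho})_+^{n/2}\leq(d-1)^{n/2}\;t\int_{S_t}|R|^{n/2}.
\end{equation}
The function $t\mapsto\int_{S_t}|R|^{n/2}$ is integrable on $(0,\infty)$. So the right side of (\ref{sphere}) tends to zero along some sequence $t_i\to\infty$. Since $n/2>d/2$ and $d\geq2$, Theorem \ref{aubry} gives
\[
\limsup_{i\to\infty}\vol(\Sigma_{t_i})\leq\vol(S^d).
\]

On the other hand, $\vol(\Sigma_t)$ is the integral over unit vectors $v$ of the Jacobian of $\exp_x$ at $tv$. This Jacobian equals $1$ at $t=0$ and is nondecreasing in $t$, because $\sec\leq0$. It must therefore be identically $1$. By Rauch's theorem, the differential of $\exp_x$ does not shorten any vector. Having determinant $1$, it is an isometry at every point. Hence $X$ is flat.
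\end{proof}

\begin{proof}[Proof of Theorem \ref{critical}]
Let $(M_i,g_i)$ be a sequence in $\I(M_0,\kappa)$ with $\int_{M_i}|\tau|^{n/2}\leq\Lambda$. The heat invariants, including the volume, do not depend on $i$. By (\ref{Rtau}) and Theorem \ref{inj}, there are $\Lambda',\iota>0$ with
\[
\int_{M_i}|R|^{n/2}\leq\Lambda',\qquad\inj(M_i)\geq\iota\qquad\text{for all }i.
\]

We claim that the numbers $K_i=\max_{M_i}|R|$ are bounded. If not, pass to a subsequence with $K_i\geq1$ and $K_i\to\infty$. Choose $x_i$ where the maximum is attained, and put $\hat g_i=K_ig_i$. For the rescaled metrics,
\[
|\hat R|\leq1,\qquad|\hat R|(x_i)=1,\qquad\sec\leq\kappa/K_i,\qquad\inj\geq\iota\sqrt{K_i},\qquad\int|\hat R|^{n/2}\leq\Lambda'.
\]
The last bound holds because this integral is scale invariant.

Let $m\geq n$. By (\ref{scale}), $|a_{m+2}(\hat g_i)|\leq|a_{m+2}(M_0)|$. Since $|\hat R|\leq1$, we also have $\int|\hat R|^{m+2}\leq\Lambda'$. Thus Lemma \ref{pointwise} applies for large $i$ and bounds all derivatives of $\hat R$ uniformly.

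By Theorem \ref{CG}, a subsequence of $(M_i,\hat g_i,x_i)$ converges to a complete pointed manifold $(X,x)$. It satisfies $\sec\leq0$, $|R|(x)=1$ and $\int_X|R|^{n/2}\leq\Lambda'$. It is also simply connected. Indeed, a loop in $X$ corresponds to a loop in a ball of fixed radius about $x_i$. For large $i$ this ball is contractible, since the injectivity radii tend to infinity, and the contraction can be carried back to $X$. By Lemma \ref{flat}, $X$ is flat. This contradicts $|R|(x)=1$ and proves the claim.

Now multiply all the $g_i$ by a single constant, chosen so that $|R|\leq1$ and $\inj\geq1$. The volumes and heat invariants are still independent of $i$. So Lemma \ref{pointwise} bounds all derivatives of the curvature. Unit balls have volume bounded below and the total volume is fixed, so the diameters are bounded. By Theorem \ref{CG}, a subsequence converges smoothly, and we undo the rescaling.

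The bounds $\sec\leq\kappa$ and $\int|\tau|^{n/2}\leq\Lambda$ pass to the limit. By the min-max principle, each eigenvalue is continuous in the metric, so the limit is isospectral to $M_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{L3thm}, $\int_M|R|^3$ is bounded on $\I(M_0,\kappa)$. The volume is fixed and $n/2\leq3$, so $\int_M|\tau|^{n/2}$ is bounded as well. Theorem \ref{critical} shows that $\I(M_0,\kappa)$ is compact.

A sequence of pairwise non-diffeomorphic manifolds has no smoothly convergent subsequence. Neither does a sequence along which some $\sup|\nabla^jR|$ tends to infinity. This proves the remaining assertions.
\end{proof}

\begin{rem}\label{cone}
Dimension six is the limit of what $a_0,\dots,a_3$ can give. Choose a smooth convex function $\phi$ with $\phi(r)=r$ for $r\leq1$ and $\phi(r)=2r-2$ for $r\geq3$. On the ball $\{r\leq1\}$ consider the metrics
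\[
dr^2+\varepsilon^2\phi(r/\varepsilon)^2g_{S^{n-1}}.
\]
They are nonpositively curved and converge to a cone as $\varepsilon\to0$. Extend them to metrics on $S^n$ which converge smoothly outside $\{r\leq1/2\}$. Then the sectional curvatures are bounded above, and $|\nabla^jR|\leq C_j\max\{r,\varepsilon\}^{-2-j}$ on the ball. Hence $a_k$ stays bounded whenever $2k<n$, while $\int|\tau|^{n/2}$ grows like $\log(1/\varepsilon)$. We do not claim that these metrics are isospectral.
\end{rem}

\section{Proof of Theorem \ref{inj}}\label{wave}

The wave trace
\[
w(t)=\sum_j\cos\big(t\sqrt{\lambda_j}\big)
\]
is a distribution on $\mathbb{R}$ determined by the spectrum. By the Poisson relation \cite{DG} applied to $M_0$, it is smooth on $(0,t_0)$. We must show that a short geodesic loop in $M$ would create a singularity. The usual trace formula does not apply, since closed geodesics of $M$ may be degenerate. We use positivity of the leading Hadamard coefficient instead, following the way B\'erard \cite{Berard} expands the wave kernel on manifolds without conjugate points.

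Put $r_\kappa=\pi/\sqrt\kappa$, and let $s$ be the length of the shortest nonconstant geodesic loop in $M$.

\begin{lemma}\label{singular}
If $\sec\leq\kappa$ and $s<r_\kappa$, then $w$ is not smooth on any neighborhood of $s$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{inj} assuming Lemma \ref{singular}]
The lemma gives $s\geq\min\{t_0,r_\kappa\}$. Geodesics of length less than $r_\kappa$ have no conjugate points, so Klingenberg's lemma gives $\inj(M)\geq\min\{r_\kappa,s/2\}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{singular}]
Fix $T$ with $s<T<r_\kappa$. For $x\in M$, the map $\exp_x$ is a local diffeomorphism on the ball $\{|v|<r_\kappa\}\subset T_xM$. Give this ball the pulled back metric. Let $e(t,x,v)$, $0\leq t<T$, be the solution of the wave equation on it with initial value $\delta_0$ and initial velocity zero. By finite propagation speed, it is supported in $\{|v|\leq t\}$.

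The push-forward of $e$ under $\exp_x$ solves the corresponding initial value problem on $M$. Hence the kernel of $\cos(t\sqrt\Delta)$ at $(x,y)$ is the sum of $e(t,x,v)$ over all $v$ with $\exp_xv=y$. Taking the trace, we get $w=w_0+w_1$ as distributions on $(0,T)$, where
\[
w_0(t)=\int_Me(t,x,0)\,dx,\qquad w_1(t)=\int_Ye(t,x,v)\,dx,
\]
and
\[
Y=\{(x,v)\in TM:\ s\leq|v|\leq T,\ \exp_xv=x\}.
\]
The set $Y$ is compact. By the implicit function theorem, the solutions of $\exp_xv=x$ near any point of $Y$ form a smooth graph over an open subset of $M$. This defines the finite measure $dx$ on $Y$.

Let $\chi_+^\alpha(u)=u_+^\alpha/\Gamma(\alpha+1)$, extended analytically to all real $\alpha$. The Hadamard construction \cite[Section 17.4]{Hormander} gives
\begin{equation}\label{hadamard}
e(t,x,v)=\sum_{k=0}^NU_k(x,v)\;t\,\chi_+^{k-(n+1)/2}\big(t^2-|v|^2\big)+e_N(t,x,v).
\end{equation}
Here the $U_k$ are smooth and $U_0>0$. The remainder $e_N$ vanishes for $t<|v|$, and has any prescribed number of continuous derivatives once $N$ is large. Setting $v=0$ shows that $w_0$ is smooth on $(0,T)$. Also, $w_1$ vanishes on $(0,s)$.

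Suppose that $w$ is smooth on an interval $(s-3\eta,s+3\eta)\subset(0,T)$. Then $w_1$ is smooth there, and so vanishes to infinite order at $s$. Choose a smooth function $\psi\geq0$, compactly supported in this interval and equal to $1$ on $[s-\eta,s+\eta]$. As $\sigma\to+\infty$,
\begin{equation}\label{upper}
L(\sigma):=\langle w_1,\psi(t)e^{-\sigma t}\rangle=O\big(\sigma^{-j}e^{-\sigma s}\big)\qquad\text{for every }j.
\end{equation}

We now bound $L(\sigma)$ from below. For $\varphi$ in a bounded subset of $C_c^\infty(\mathbb{R})$, we have uniformly
\[
\langle\chi_+^\alpha(u),\varphi(u)e^{-\sigma u}\rangle=\sigma^{-\alpha-1}\big(\varphi(0)+O(\sigma^{-1})\big).
\]
For $\alpha>-1$ this follows from Taylor's formula, and the general case follows by integrating by parts. For $t>0$ we may write
\[
\chi_+^\alpha(t^2-|v|^2)=(t+|v|)^\alpha\,\chi_+^\alpha(t-|v|).
\]
Insert this in (\ref{hadamard}), with $N$ so large that $e_N$ is continuous. The remainder contributes $O(\sigma^{-1}e^{-\sigma|v|})$. We obtain, uniformly on $Y$,
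\[
\langle e(\cdot,x,v),\psi e^{-\sigma t}\rangle=\sigma^{(n-1)/2}e^{-\sigma|v|}\Big(\psi(|v|)\,b(x,v)+O(\sigma^{-1})\Big),
\]
where $b=U_0\,|v|\,(2|v|)^{-(n+1)/2}$ is bounded below by a positive constant.

For large $\sigma$, the expression in parentheses is at least $c>0$ wherever $|v|\leq s+\eta$. The rest of $Y$ contributes $O(\sigma^{(n-1)/2}e^{-\sigma(s+\eta)})$. Near a shortest loop, $|v|$ is a smooth function of $x$ which takes the value $s$. So the part of $Y$ where $|v|\leq s+1/\sigma$ has measure at least $c\sigma^{-n}$. Altogether,
\[
L(\sigma)\geq c\,\sigma^{(n-1)/2-n}e^{-\sigma s}
\]
for all large $\sigma$. This contradicts (\ref{upper}).
\end{proof}

\end{document}
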